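\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\diam}{diam}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BH}{\mathbb H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\step}[2]{\vskip 8pt\noindent\emph{Step #1. #2}}

\begin{document}

\title[An explicit genus bound for Heegaard splittings]{An explicit bound for the genus of irreducible Heegaard splittings of non Haken 3-manifolds}
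\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an irreducible Heegaard splitting of a closed non Haken hyperbolic 3-manifold of volume $V$ and injectivity radius at least $\rho\le1$ has genus at most $(2^V/\rho)^{CV^2}$, with $C$ an absolute constant. The bound $2^{Ct^3}$ follows for every closed non Haken 3-manifold with $t$ tetrahedra, hyperbolic or not. For bounded volume our estimates are polynomial in $1/\rho$ and exponential in $t$, and both rates are optimal.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

To list the irreducible Heegaard splittings of a closed 3-manifold $M$ one must first know how large their genus can be. Let $G(M)$ be the supremum of these genera. Casson and Gordon found Haken manifolds with $G(M)=\infty$; see \cite{MS}, \cite{MSS}.

Tao Li \cite{Li1}, \cite{Li2} proved that $G(M)$ is finite when $M$ is non Haken. His proof passes to limiting laminations and gives no bound. Colding and Gabai \cite{CG} showed that an upper bound is effectively computable when $M$ is also hyperbolic, which led to the classification in \cite{CGK}. Kalelkar \cite{Ka} used their argument to describe the strongly irreducible splittings of Haken hyperbolic manifolds. As far as we know, no explicit bound for $G(M)$ has been given. We give one here and show that it has the right order when the volume is bounded.

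Throughout, $N$ is a closed orientable hyperbolic 3-manifold of volume $V$, and $\rho=\min(1,\inj N)$. Let $\ell_1,\dots,\ell_k$ be the lengths of the primitive closed geodesics shorter than a fixed small constant $\mu$, and put $\Lambda=\sum\log(1/\ell_i)$. The letters $C$ and $c$ denote positive absolute constants, which may change from line to line.

\begin{theorem}\label{main}
If $N$ has a strongly irreducible Heegaard splitting of genus greater than $\exp(CV(V^2+\Lambda))$, then $N$ is Haken. In particular, if $N$ is non Haken, then
$$G(N)\le (2^V/\rho)^{CV^2}.$$
\end{theorem}

There are two main ingredients. The first says that a splitting of large genus winds slowly, and many times, around a closed surface. The exact meaning is given in Definition \ref{spiraldef}.

\begin{theorem}\label{spiral}
Let $S\subset N$ be a strongly irreducible Heegaard surface of genus $g$ and let $L\ge10$. If $g\ge(VL/\rho)^{CV}$, then after an isotopy $S$ $L$-spirals about a closed surface $K$.
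\end{theorem}

\begin{theorem}\label{short}
If $S$ $L$-spirals about $K$ and $K$ is compressible, then $K$ has a compressing disc whose boundary has length at most $e^{C(V^2+\Lambda)}\log g$. The constant does not depend on $L$.
\end{theorem}

In terms of triangulations, hyperbolicity can be dropped.

\begin{corollary}\label{triang}
If $M$ is a closed orientable non Haken 3-manifold with a triangulation of $t$ tetrahedra, then $G(M)\le2^{Ct^3}$. If $M$ is hyperbolic of volume $V$, then $G(M)\le2^{CV^2t}$. If it is not hyperbolic, then $G(M)\le 2^{Ct}$.
\end{corollary}

So for bounded volume $G(N)$ is at most polynomial in $1/\rho$ and exponential in $t$. Only the constants in the exponents can be improved, and volume alone gives no bound.

\begin{theorem}\label{examples}
There are closed non Haken hyperbolic 3-manifolds $N_j$ of bounded volume, with triangulations of $t_j\to\infty$ tetrahedra, such that
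$$G(N_j)\ge 2^{ct_j}\qquad\text{and}\qquad G(N_j)\ge c\,(\inj N_j)^{-1/2}.$$
\end{theorem}

We do not know the correct dependence on the volume. In particular we have not been able to lower the exponent $3$ in Corollary \ref{triang} to $1$.

The proof of Theorem \ref{main} goes as follows. Make $S$ a minimal surface of index at most one. Locally it is then a stack of nearly parallel sheets. The numbers of sheets between the points of a net are governed by $CV$ integers, however deep the Margulis tubes are. Dirichlet's approximation theorem gives a modulus $n$ of which all these integers are nearly multiples. Keeping the sheets numbered about $\pm n/4$ modulo $n$ and averaging them produces $K$. If $K$ compresses, then normal surface theory gives a short compressing curve. This can be turned into a curve which lifts to a closed curve deep inside the stack, and that yields a weak reduction.
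\vskip8pt

\noindent\emph{Comparison with earlier work.} The use of index one minimal surfaces, and of their negative curvature to exclude large discs and annuli, is taken from \cite{CG}. Our Lemma \ref{tube} is in the spirit of the treatment of cusps there. The final weak reduction follows Moriah, Schleimer and Sedgwick \cite{MSS}, who proved that if $H+nK$ is strongly irreducible for arbitrarily large $n$ and $K$ has genus at least two, then $K$ is incompressible. Their argument needs $H$ and $K$ fixed and $n$ large. The new points are that Diophantine approximation extracts a suitable $K$ from a single splitting, with no splitting of branched surfaces, and that a Margulis tube costs only a power of the length of its core. In \S4 we use the parallelity bundle idea of Lackenby \cite{La} and the determinant estimate of \cite{HLP}.
\vskip8pt

Notation and elementary facts are collected in \S1 and the minimal surface estimates in \S2. Theorems \ref{spiral} and \ref{short} are proved in \S3 and \S4, and Theorem \ref{main} and its corollary in \S5. The examples are in \S6. We end in \S7 with the conjectural optimal bound.

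\section{Basic definitions and facts}

All 3-manifolds are orientable, and non Haken manifolds are irreducible. An irreducible splitting of a non Haken manifold is strongly irreducible \cite{CaGo}. A \emph{meridian} of a two-sided surface is the boundary of a compressing disc. We write $\cB_s(x)$ for an intrinsic ball in a surface, $B(x,s)$ for a ball in $\BH^3$, and a tilde for the full preimage in $\BH^3$. We use absolute constants
$$1\gg\delta\gg\sigma\gg\delta_1\gg\eta\gg\tau\gg\delta_2,$$
each chosen small in terms of the preceding ones. A constant $C$ that multiplies one of them depends only on the preceding ones.

\begin{lemma}\label{nesting}
Let $M=H_1\cup_SH_2$ be strongly irreducible. Suppose that an essential simple closed curve $\lambda\subset S$ bounds an embedded disc transverse to $S$, and is a boundary component of properly embedded annuli $A_1\subset H_1$ and $A_2\subset H_2$. Then some $\partial A_i$ bounds an annulus in $S$.
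\end{lemma}

\begin{proof}
By Scharlemann's no nesting lemma \cite[Lemma 2.2]{Sc}, $\lambda$ bounds a disc in one of the handlebodies, say $H_1$. So it bounds none in $H_2$, and $A_2$ is incompressible. Boundary compressing $A_2$ gives a disc in $H_2$ disjoint from $\lambda$. This disc must be inessential, so $\partial A_2$ bounds an annulus in $S$.
\end{proof}

Choose $\mu$ so that the geodesic of length $\ell_i$ is the core of a Margulis tube $U_i$ of radius $R_i\ge10$. Outside these tubes the injectivity radius is at least $c$. The torus $\partial U_i$ is flat, with systole at least $c$ and area $a_i=\pi\ell_i\sinh2R_i$. Thus
\begin{equation}\label{tubefacts}
c\le a_i,\qquad \textstyle\sum a_i\le CV,\qquad k\le CV,\qquad \diam\partial U_i\le Ca_i,\qquad e^{2R_i}\le CV/\ell_i .
\end{equation}
Also $\log(1/\rho)\le\Lambda+C$ and $\Lambda\le CV\log(1/\rho)$.

In a tube let $r$ be the distance to the core and $T_r$ the torus at distance $r$. For $r\ge1$ it is uniformly bi-Lipschitz to $\partial U_i$ scaled by $e^{r-R_i}$. Call $U_i$ \emph{deep} if $\diam T_5\le\delta_2$. In that case let $r_i$ be the largest radius with $\diam T_{r_i}\le\delta_2$, and put $W_i=\{r\le r_i-2\}$. Let $N_0$ be the closure of $N\setminus\bigcup W_i$.

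\begin{lemma}\label{volume}
$N_0$ is covered by $CV$ balls of radius $\eta$, the injectivity radius on $N_0$ is at least $c/V$, and $\int_{N_0}\min(1,\inj_x)^{-3}dx\le CV^2$.
\end{lemma}

\begin{proof}
This is clear outside the tubes. In $U_i\cap N_0$ the depth $s=R_i-r$ satisfies $e^s\le Ca_i$. For $r\ge1$ the torus at depth $s$ has area at most $Ca_ie^{-2s}$, is covered by $C(1+a_ie^{-s})$ balls, and lies where $\inj\ge ce^{-s}$. Summing over $s$ gives $Ca_i$ balls and a contribution $Ca_i^2$ to the integral. If $U_i$ is not deep, then $\ell_i\ge c/a_i$. The region $r\le1$ then needs $C$ balls and contributes at most $C\ell_i^{-2}\le Ca_i^2$. Now use \eqref{tubefacts}.
\end{proof}

\begin{lemma}\label{balls}
Let $F$ be a closed orientable surface of curvature at most $-1/4$ and area at most $Cg$, where $g\ge2$. Suppose that $\area\cB_1(x)\ge c\rho^2$. Then for a suitable $r_*=C\log(g/\rho)$ the image of $\pi_1\cB_{r_*}(x)$ in $\pi_1F$ is not cyclic.
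\end{lemma}

\begin{proof}
Otherwise the ball lifts to a cover of $F$ which is a plane or an annulus. Let $d$ be the distance there from a point or from the closed geodesic. The field $\tanh(d/2)\nabla d$ has length at most $1$ and divergence at least $1/2$. So $a(s)=\area\cB_s(x)$ satisfies $a'\ge a/2$ for $s\le r_*$, and $c\rho^2e^{(r_*-1)/2}\le Cg$.
\end{proof}

\section{Minimal surfaces in hyperbolic 3-manifolds}

Let $S\subset N$ be a strongly irreducible Heegaard surface of genus $g$. The following was conjectured by Pitts and Rubinstein.

\begin{theorem}[Ketover--Liokumovich--Song \cite{KLS}]\label{kls}
Either $S$ is isotopic to a minimal surface of index at most one, or it is isotopic to the boundary of a tubular neighborhood of a one-sided minimal surface, with a vertical handle attached. In the second case the double cover of the one-sided surface is stable.
\end{theorem}

Put $S$ in such a position. In the second case take the neighborhood and the handle arbitrarily thin. Away from the handle, the estimates below for minimal surfaces then hold with an arbitrarily small error, which we ignore.

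\begin{lemma}\label{estimates}
There is a point $p\in S$ with the following properties. Call a point \emph{good} if it lies outside $\cB_{1/3}(p)$ and \emph{bad} otherwise.
\begin{enumerate}
\item Outside $\cB_{1/4}(p)$ the second fundamental form $A$ and each of its derivatives are bounded by absolute constants.
\item $\area\cB_{1/2}(p)\le C$ and $cg-C\le\area S\le Cg$.
\item No disc or annulus in $S$ contains a ball $\cB_{r_*}(x)$ of good points.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Schoen's estimate \cite{S}: on a stable two-sided minimal surface $|A|\le C/\min(1,d)$, where $d$ is the intrinsic distance to the boundary. Bounds for the derivatives follow by elliptic regularity.

Suppose first that $S$ is minimal, and let $\kappa=1+|A|^2/2$ be minus its curvature. Gauss--Bonnet gives $\int\kappa=4\pi(g-1)$. This bounds the area from above, and (3) follows from Lemma \ref{balls}. If all balls of radius $1/100$ are stable, then $|A|\le C$ and any $p$ will do. Otherwise let $s_0$ be the supremum of the radii for which all balls are stable, and choose $p$ with $\cB_{2s_0}(p)$ unstable. The complement of this ball is stable, which gives (1). Moreover $|A|\le C/s_0$ everywhere, so $\cB_{4s_0}(p)$ has area at most $Cs_0^2$ and total curvature at most $C$.

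For (2) we use Pogorelov's argument; compare \cite{CM}. Let $d$ be the distance from $p$ and $a=\area\cB_{1/2}(p)$. The length of $\partial\cB_s(p)$ grows at a rate at most $2\pi+\int_{\cB_s(p)}\kappa$ \cite{Ha}. Integrating twice,
$$a\le\pi/4+\tfrac12\textstyle\int\kappa\,(\tfrac12-d)_+^2 .$$
Let $\phi$ be $(\frac12-d)_+$ times a cutoff rising from $0$ to $1$ on $2s_0\le d\le4s_0$. Stability gives $\int(2\kappa-4)\phi^2\le\int|\nabla\phi|^2\le a+C$, and $4\int\phi^2\le a$. Hence $\int\kappa(\frac12-d)_+^2\le a+C$, and so $a\le C$. Then $\int_{\cB_{1/4}(p)}\kappa\le C$ as well, and the lower bound for the area follows from (1) and Gauss--Bonnet.

In the one-sided case take $p$ on the handle and apply the above to the stable double cover. For (3), note that compressing the handle turns a disc or annulus containing it into discs.
\end{proof}

Through each good point of $\tilde S$ there passes a graph of definite size with bounded derivatives. By the Harnack inequality and Schauder estimates, two such graphs at distance $d$ are $Cd$-close in $C^2$, since they are disjoint or overlap.

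\begin{definition}
A \emph{sheet at} $y\in\BH^3$ is a component of $\tilde S\cap B(y,2\delta)$ containing a good point of $B(y,\delta)$. The sheets at $y$ are nearly flat, nearly parallel discs. Each separates the ball, and they are linearly ordered.
\end{definition}

By averaging the normal lines at nearby good points we obtain a line field $\xi$ on the $\delta_1$-neighborhood of the good set. It has bounded derivatives and is nearly normal to all nearby sheets.

\begin{lemma}\label{tube}
Let $x$ be a good point in a deep tube, with $r(x)\le r_i$, and let $\mathbf n$ be the normal to $S$. There is a Killing field $X$, tangent to the tori $T_r$, with $|X|\le1$ on $B(x,1)$ and $|\langle X,\mathbf n\rangle(x)|\ge\sigma$. In particular $|\nabla^Sr|\ge\sigma$ at $x$ if $r(x)>0$.
\end{lemma}

\begin{proof}
Work in $\BH^3$. Let $\mathfrak a$ be the plane spanned by translation along the core and rotation about it, normed by the supremum on $B(x,1)$. The elements whose time one maps are deck transformations form a $C\delta_2$-dense lattice in $\mathfrak a$.

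Let $X$ be a unit vector and $u_X=\langle X,\mathbf n\rangle$. Approximate $\sqrt{\delta_2}X$ by a lattice element. It moves the sheet through $x$ to a graph which is disjoint from that sheet or equal to it. Hence, after a change of sign, $u_X\ge-C\sqrt{\delta_2}$ on the sheet. If $|u_X(x)|<\sigma$, then $|\nabla u_X(x)|\le C\sqrt\sigma$, because $u_X$ has bounded second derivatives.

Suppose this holds for every unit $X$, and fix a small $r_0$ before choosing $\sigma$. If $r(x)\ge r_0$, then $\mathfrak a$ spans the tangent plane of the torus through $x$. Smallness of $u_X(x)$ and $\nabla u_X(x)$ says that $S$ has nearly the same tangent plane and second fundamental form as the torus. But the torus has mean curvature at least $2$. If $r(x)\le r_0$, the translation shows that $S$ is nearly parallel to the core. Then the rotation has $|\nabla u_X(x)|\ge c$. Both cases are contradictory.
\end{proof}

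\section{Spirals}

\begin{definition}\label{spiraldef}
We say that $S$ \emph{$L$-spirals} about the closed connected two-sided surface $K$ if there are a collar $K\times[-h,h]$ of $K=K\times0$, with $h\ge100$, and a piecewise smooth map $f:K\to\BR/\BZ$ such that the following hold.
\begin{enumerate}
\item $S$ meets the collar in $\{(x,s):s\equiv f(x)\}$. This set consists of good points, and its projection to $K$ is locally 2-bi-Lipschitz.
\item A path in $S$ of length at most $L$ which starts where $|s|\le h/2$ stays in the collar, and $s$ varies along it by at most $h/20$.
\item $\area K\le Cg$. Locally $K$ is a graph over a sheet, with bounded derivatives and $C^2$-norm at most $C\eta$.
\end{enumerate}
\end{definition}

By (3), $K$ has curvature at most $-1/2$ and mean curvature at most $1/2$ in absolute value. So it has genus at least two, and Lemma \ref{balls} applies at all of its points.

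For $x\in B(y,\delta)$ let $u_y(x)$ be the signed number of sheets at $y$ that separate $x$ from $y$, and put $\nu(y,x)=|u_y(x)|$. The function $\nu$ is invariant under deck transformations. Put $E=C\rho^{-3}$.

\begin{lemma}\label{count}
If $x,x'\in B(y,\delta/2)$, then $\nu(x,x')$ and $|u_y(x)-u_y(x')|$ differ by at most $E$.
\end{lemma}

\begin{proof}
Up to an error of two, both numbers count sheets crossing the segment $[x,x']$. A sheet counted only once meets the segment at a bad point. It therefore contains a disc of area at least $c$ lying over $\cB_{1/2}(p)$. These discs are disjoint. A unit ball contains at most $C\rho^{-3}$ points of any orbit, so Lemma \ref{estimates}(2) bounds their number.
\end{proof}

Given a real number $n>0$, write $\|a\|$ for the distance from $a$ to $n\BZ$. For three points in a ball of radius $\delta/2$, Lemma \ref{count} gives
\begin{equation}\label{triangle}
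\|\nu(x,x'')\|\le\|\nu(x,x')\|+\|\nu(x',x'')\|+3E .
\end{equation}

\begin{lemma}\label{net}
There are an $\eta$-dense set $Z\subset N$ containing $p$, with $|Z|\le(2V/\rho)^C$, and integers $b_1,\dots,b_d$ with $d\le CV$, which have the following property. If $n>0$, $e\ge E$ and all $\|b_j\|\le e$, then
$$\|\nu(z,z')\|\le(2V/\rho)^Ce\qquad\text{for all } z,z'\in\tilde Z \text{ with } d(z,z')\le\delta_1.$$
\end{lemma}

\begin{proof}
In each deep tube consider the interval $[2,r_i]$. If $p$ lies in the tube, delete the values within $2$ of $r(p)$. Each remaining interval $[a,b]$ of length at least $2$ defines a \emph{shell}, which contains no bad points. By Lemma \ref{tube}, either $S$ misses the shell or a gradient line of $r|_S$ crosses it. Choose \emph{special} points at radii $a+1,\,a+1+\eta/2,\dots$ up to $b-1$. Put them on such a line, or on a radial segment if $S$ misses the shell. By \eqref{tubefacts} a shell has at most $C\log(2V/\rho)$ special points. By Lemma \ref{volume} we can complete them to an $\eta$-dense set $Z$ by adding an $\eta/2$-separated set of $CV$ \emph{ordinary} points, including $p$. After a tiny perturbation no point of $Z$ is on a core.

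The $b_j$ are the following values of $\nu$.

(a) For each pair of points of $Z$ within $\delta_1$ of each other, not both special, choose lifts within $\delta_1$ and record $\nu$. For a pair of special points choose lifts on the same lift of their line or segment. These are within $C\delta_1/\sigma$ of each other, and $\nu=0$.

(b) For each ordinary point $z$ in a tube choose a reduced basis $v_1,v_2$ for the lattice of the flat torus through $z$. Record $\nu(z,v_jz)$ whenever $v_j$ has length at most $\delta/2$.

(c) For each shell choose one basis $v_1,v_2$, reduced on its outer torus. It is reduced up to a bounded factor throughout the shell. Record $\nu(z,v_jz)$ at one special point $z$. By \eqref{triangle} and (a), $\|\nu(z,v_jz)\|$ changes by at most $CE$ from one special point to the next.

This makes $CV$ integers. Any pair $z,z'$ as in the statement is, up to a deck transformation, of the form $z,\gamma z''$, where $z,z''$ is a pair from (a) and $\gamma$ moves $z''$ by at most $C\delta_1/\sigma$. If $\gamma\ne1$, then $z''$ lies over a tube and $\gamma=m_1v_1+m_2v_2$, with each $m_jv_j$ of length at most $C\delta_1/\sigma$. Either $v_j$ acts trivially or $|m_j|\le C/\rho$. So $z''$ is joined to $\gamma z''$ by at most $C/\rho$ steps $\pm v_j$, all within $\delta/10$ of $z''$. Apply \eqref{triangle} along this chain.
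\end{proof}

\noindent\emph{Proof of Theorem \ref{spiral}.} Put $\epsilon=c/L$ with $c$ small.

\step{1}{The modulus.} Let $n_0$ be the maximum of $\nu(z,z')$ over pairs in $\tilde Z$ within $\delta_1/2$ of each other. All sheets meeting a ball of radius $\eta$ separate one such pair, namely net points near the two points at distance $5\eta$ in the normal direction. By Lemma \ref{estimates}(2) it follows that $g\le(2V/\rho)^C(n_0+1)$.

Put $\epsilon'=\epsilon(2V/\rho)^{-C}$. By Dirichlet's theorem there is an integer $1\le q\le(2/\epsilon')^d$ such that each $qb_j/n_0$ is within $\epsilon'$ of an integer. Let $n=n_0/q$, so that $\|b_j\|\le\epsilon'n$. The hypothesis on $g$ makes $\epsilon'n\ge E$. Lemma \ref{net} now gives
\begin{equation}\label{mod}
\|\nu(z,z')\|\le\epsilon n\qquad\text{for all } z,z'\in\tilde Z \text{ with } d(z,z')\le\delta_1 .
\end{equation}

\step{2}{The level function.} For $y\in\BH^3$ choose $z(y)\in\tilde Z$ within $\eta$ of $y$, measurably and equivariantly. Let $\psi$ be a smooth radial bump function of integral one, supported within distance $\delta_1/4$. Define
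$$\theta(x)=\int\psi(d(x,y))\,\|\nu(z(y),x)\|\,dy .$$
This descends to $N$. By \eqref{triangle} and \eqref{mod},
\begin{equation}\label{level}
\theta(x)=\|\nu(z,x)\|+O(\epsilon n)\qquad\text{for all } z\in\tilde Z \text{ with } d(z,x)\le\delta_1/2 .
\end{equation}
For fixed $z$ the number $\nu(z,x)$ is locally constant as $x$ moves in $\tilde S$, so $\theta$ is smooth on $S$. The values being averaged differ by $O(\epsilon n)$. Therefore the gradient of $\theta|_S$ is $O(\epsilon n)$, and so are its higher derivatives on the good set. Since $p\in Z$, we have $\theta=O(\epsilon n)$ at all bad points. Since $n_0\ge n$, there is a point of $S$ with $\theta=n/4+O(\epsilon n)$.

\step{3}{Clusters.} Let $x\in\tilde S$ have $0.24n\le\theta(x)\le0.26n$. Then $x$ is good. Let $J$ be the arc of $\xi$ of length $30\eta$ centered at $x$, and take $z\in\tilde Z$ within $\eta$ of $x$. Along $J$ the function $u=u_z$ is monotone, it changes by one across each sheet, and $\theta=\|u\|+O(\epsilon n)$.

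Choose $z_\pm\in\tilde Z$ within $\eta$ of the two points of $J$ at distance $10\eta$ from $x$. The sheets are nearly normal to $J$, so up to an error of one the values $u(z_\pm)$ are attained on $J$, on opposite sides of $x$. By \eqref{mod} they are within $\epsilon n$ of multiples of $n$. Hence $x$ lies in a subarc $J'$ along which $\|u\|$ increases from $0.1n$ to $0.4n$. All points of $\tilde S\cap J'$ are good, so they all lie on sheets. Thus, up to $O(\epsilon n)$, $\theta$ counts these points in order.

Fix a smooth $\chi:\BR\to[0,1]$ supported in $[0.2495,0.2505]$ and equal to $1$ near $1/4$. Give each point of $S$ the weight $w=\chi(\theta/n)$. A \emph{cluster} is the set of points of positive weight on an arc such as $J'$. Let $K'$ be the set of weighted barycenters of clusters, taken with respect to arclength along $\xi$.

In a flow box for $\xi$ the sheets meeting $J'$ are graphs of functions $h_j$, and $K'$ is the graph of $\sum w_jh_j/\sum w_j$. There are at most $n$ terms, $\sum w_j\ge cn$, and the $w_j$ have derivatives $O(\epsilon)$. The $h_j$ are $C\eta$-close to each other in $C^2$. So the graph satisfies the local condition in Definition \ref{spiraldef}(3). Distinct clusters on a leaf of $\xi$ span disjoint arcs, and $S$ is compact. Hence $K'$ is a nonempty closed embedded surface, transversely oriented by the direction in which $\theta$ increases. Let $K$ be a component.

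\step{4}{The collar.} Put $h=n/10$. On the arc $J'$ through a point of $K$ let $s$ be the piecewise linear function of arclength which vanishes at that point and increases by one from each point of $S$ to the next. Then $|s-(\theta-n/4)|\le h/100$ on $S\cap J'$. The subarcs $|s|\le h$ are pairwise disjoint. They form a collar satisfying (1), and $\area K\le C\area S\le Cg$. Along a path in $S$ of length at most $L$, the function $\theta$ changes by $O(\epsilon nL)\le h/100$. This gives (2).\qed

\section{Short meridians}

\noindent\emph{Proof of Theorem \ref{short}.} Let $Y$ be $N$ cut along $K$. A closed surface in $\BH^3$ has a point of mean curvature at least $2$. So $K$ lies in no ball, and $Y$ is irreducible.

\step{1}{$Y$ is the union of an $I$-bundle and a piece of bounded complexity.} The surface $K$ is uniformly transverse to $\xi$. Hence the arcs of $\xi$ in $Y$ with both ends on $K$ and length less than $2\tau$ form an $I$-bundle.

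Suppose that $K$ contains a point $x$ of a deep tube with $r(x)\le r_i-1$. By Lemma \ref{tube} and Definition \ref{spiraldef}(3), a unit field $X\in\mathfrak a$ is transverse to $K$ near $x$ by a definite amount. The maps $\exp(tX)$ are within $C\delta_2$ of deck transformations. So translates of $\tilde K$ cut the arcs of $\xi$ in a ball of radius $c\sigma$ about $x$ into pieces of length at most $C\delta_2/\sigma<\tau$. This ball covers all tori at nearby radii, and we can repeat the argument there. Thus each $W_i$ is either at distance at least $1$ from $K$, or is covered by arcs of length less than $\tau$.

Put $\lambda(x)=\min(\tau,\inj_x)$. Choose a compact sub-bundle $\cI$ that contains all arcs of length at most $\tau$ and whose frontier annuli have bounded geometry at scale $\lambda$. Let $P$ be the closure of $Y\setminus\cI$. It consists of $P\cap N_0$ and some of the $W_i$. In $P$, distinct local sheets of $K$ are at least $c\tau$ apart. So $P\cap N_0$ is a manifold with corners, of bounded geometry at scale $\lambda$. By the standard construction from a net (see \cite{CMS}) and Lemma \ref{volume}, it has a triangulation with
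$$m\le CV^2$$
tetrahedra and edges of length at most $1$, in which the frontier annuli are subcomplexes subdivided along fibers. The curves in which these annuli meet $K$ have total length at most $Cm$. So we may assume that none of them is a meridian.

\step{2}{Removing inessential parts.} Call a component of $\cI$ \emph{small} if some component of its horizontal boundary has cyclic image in $\pi_1K$, and \emph{large} otherwise.

The base of a small component is a sphere or projective plane with holes. By Lemma \ref{balls} each of its points is within $Cr_*$ of its boundary. So it can be cut into a polygon by arcs of length at most $Cr_*$, at most one for each boundary curve. The bundle over the polygon is a ball, which we triangulate as a cone. In this way we add all small components to $P$, using $O(m)$ tetrahedra. Every edge lying in $K$ is homotopic in $K$, relative to its ends, to a path of length at most $Cmr_*$.

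Suppose that a frontier annulus of a large component has a boundary curve which is trivial in $K$. The other one bounds a disc in $Y$ and is not a meridian, so it is trivial too. The two discs in $K$ contain no horizontal boundary of a large component. So they are disjoint, and together with the annulus they bound a ball. Regard this ball as $D^2\times I$ and move it into the bundle.

We now have $Y=P'\cup\cI'$, where the base of each component of $\cI'$ has negative Euler characteristic. The frontier annuli are incompressible, and their boundary curves are essential in $K$.

\step{3}{A model.} Call a properly embedded disc in $P'$ a \emph{witness} if its boundary is either an essential curve in $K$, or the union of an arc in $K$ and a spanning arc of a frontier annulus. In the second case the disc is a \emph{monogon}. Let $Y_0$ be obtained from $P'$ by attaching a copy of $(\text{one-holed torus})\times I$ along each frontier annulus. It is irreducible, and $P'$ is $\pi_1$-injective in it.

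A compressing disc $D$ for $\partial Y$ or $\partial Y_0$ yields a witness as follows. Remove closed curves of intersection with the frontier annuli by an isotopy. Remove arcs that are inessential in an annulus by boundary compressing $D$, keeping an essential piece each time. If no arcs remain, then $D\subset P'$. Otherwise an outermost arc cuts off a monogon, since no such disc lies in an $I$-bundle.

So a witness exists, because $K$ is compressible. It follows that $\partial Y_0$ is compressible. Indeed, a witness of the first kind compresses $\partial Y_0$. So do two copies of a monogon joined by the vertical rectangle over a nonseparating arc of the one-holed torus.

\step{4}{A small witness.} The complement in $Y_0$ of the tubes $W_i$ it contains has a triangulation with $O(m)$ tetrahedra. By adding collars we may assume that each $\partial W_i$ has the one-vertex triangulation given by a reduced basis. By \eqref{tubefacts} and Lemma \ref{volume}, the normal curve bounding a disc in $W_i$ has weight at most $CV^2/\ell_i$. Extend over each $W_i$ by a layered triangulation \cite[Theorem 4.1]{JS}. We will not need to bound its size. We use two known results.
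\begin{itemize}
\item In any triangulation of a compact irreducible 3-manifold with compressible boundary, some compressing disc is a fundamental normal surface (\cite{JT}, \cite[Theorem 4.1.13]{Ma}).
\item A connected planar normal surface in a layered solid torus is a disc or an annulus \cite[Proposition 4.2]{JS}.
\end{itemize}

Let $D\subset Y_0$ be such a fundamental disc. A curve of $D\cap\partial W_i$ is null-homotopic in $Y_0$, hence in $P'$, hence in $N$. The core of $W_i$ has infinite order in $\pi_1N$, so the curve bounds a disc in $W_i$. On a one-vertex torus there are just two such normal curves, one trivial and one essential. So the components of $D\cap W_i$ have at most five different boundaries.

Consider the following linear system. Its unknowns are the numbers of normal discs outside the $W_i$, of the types that occur in $D$, and the numbers of components in $W_i$ with each of the boundaries that occur. Its equations are the matching equations, including those along the $\partial W_i$. The solution given by $D$ is not a sum of two nonzero nonnegative integer solutions. For otherwise we could distribute the components of $D\cap W_i$ accordingly and decompose $D$.

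The matrix has $O(m)$ columns. At most five for each tube have norm up to $CV^2/\ell_i$, and the others have bounded norm. By Cramer's rule and Hadamard's inequality, each extreme ray of the solution cone contains an integer point with entries at most $C^m\prod(CV^2/\ell_i)^5$. An indecomposable solution is a combination of $O(m)$ such points with coefficients at most $1$. Therefore $D$ has at most
$$\Delta=e^{C(V^2+\Lambda)}$$
normal discs outside the $W_i$.

Apply the procedure of Step 3 to $D$. There are at most $C\Delta$ boundary compressions, and each adds to the boundary part of a frontier curve. If we end with a monogon, slide its spanning arc to a fiber. The part in $K$ of the boundary of the resulting witness is homotopic in $K$, relative to its ends, to a path of length at most $Cm^2r_*\Delta$. If the witness is of the first kind, then its geodesic representative is the required meridian.

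\step{5}{Closing a monogon.} Let the monogon meet a large component of $\cI$ in the fiber over the point $x$ of its base $F$. Let $F'\supset F$ be the corresponding base in $\cI'$. For a loop $\beta$ in $F'$ at $x$, the vertical rectangle over $\beta$ and two copies of the monogon form a disc in $Y$. Call its boundary $\gamma_\beta$. The disc can be embedded if $\beta$ is simple. The classes $\beta$ for which $\gamma_\beta$ is null-homotopic in $K$ form a subgroup $H$ of the free group $\pi_1F'$.

We claim that $H$ is cyclic. If not, it contains two noncommuting orientation preserving elements. These lift to loops $\beta_1,\beta_2$ in the horizontal boundary. Let $\iota$ be the involution of the horizontal boundary that exchanges the ends of each fiber. Lift $\iota$, using the arc of the monogon, to a homeomorphism between two subsurfaces of the universal cover of $K$. By the definition of $H$ this lift commutes with $\beta_1$ and $\beta_2$. So it fixes the four endpoints of their axes. But $\iota$ reverses orientation, so the lift reverses the cyclic order of these endpoints. This proves the claim.

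A shortest path in $F$ which stays within $Cr_*$ of $\partial F$ has length at most $Cmr_*$. So the ball of radius $Cmr_*$ about $x$ in $F$ either is all of $F$, or lies under a ball of radius $r_*$ in $K$. In both cases its image in $\pi_1F'$ is not cyclic, by largeness or by Lemma \ref{balls}. This image is generated by simple loops of length at most $Cmr_*$, each formed from two shortest paths and a short arc. One of these loops $\beta$ is not in $H$. Then $\gamma_\beta$ is a meridian, and its geodesic representative has length at most $Cm^2r_*\Delta\le e^{C(V^2+\Lambda)}\log g$.\qed

\section{Proof of Theorem \ref{main}}

\begin{proposition}\label{nomeridian}
If $S$ $L$-spirals about $K$ and $L\ge3r_*$, then $K$ has no meridian of length at most $L/2$.
\end{proposition}

\begin{proof}
Let $\gamma$ be such a meridian. It lifts to a path in $S$ of length at most $L$. So a real lift of $f$ varies by at most $h/20$ as one goes once around $\gamma$. We first find a meridian $\gamma'$ on which $f$ has degree zero and varies by at most $h/8$.

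If $f|_\gamma$ has degree zero, take $\gamma'=\gamma$. Otherwise some component of a generic level set of $f$ has nonzero algebraic intersection number with $\gamma$. It therefore has two consecutive crossings of the same sign, possibly equal. The arc $\alpha$ between them joins the two sides of $\gamma$, and $f$ is constant on it. Let $\gamma'$ be the boundary of a thin neighborhood of $\gamma\cup\alpha$. It bounds a one-holed torus, so it is essential and $f$ has degree zero on it. It also bounds the band sum along $\alpha$ of two copies of the compressing disc. It runs twice along each of $\gamma$ and $\alpha$, so $f$ varies by at most $h/8$.

Thus $\gamma'$ lifts to a simple closed curve $\lambda\subset S$ with $|s|\le h/4$. Let $\lambda_\pm$ be the lifts one unit above and below it. The vertical annuli from $\lambda$ to $\lambda_\pm$ lie one in each handlebody. The compressing disc for $\gamma'$ can be made vertical in the collar, so $\lambda$ bounds an embedded disc transverse to $S$. By Lemma \ref{nesting} there is a surface $\Sigma\subset S$ which is either a disc bounded by $\lambda$, or an annulus bounded by $\lambda$ and one of $\lambda_\pm$.

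By Definition \ref{spiraldef}, the points of $S$ within $3r_*$ of $\partial\Sigma$ lie in the collar and are good. So by Lemma \ref{estimates}(3) every point of $\Sigma$ is within $r_*$ of $\partial\Sigma$. Hence $\Sigma$ lies in the covering space $\{(x,s)\in K\times\BR:s\equiv f(x)\}$ of $K$. This is impossible. Distinct closed lifts of $\gamma'$ are homotopic to distinct closed geodesics, so they are essential and not homotopic to each other.
\end{proof}

\noindent\emph{Proof of Theorem \ref{main}.} Let $S$ be strongly irreducible of genus $g$. Put $L=e^{C_1(V^2+\Lambda)}\log g$, with $C_1$ so large that $L\ge 10$, $L\ge3r_*$, and $L/2$ exceeds the bound in Theorem \ref{short}. Then
$$CV\log(VL/\rho)\le C_2V(V^2+\Lambda+\log\log g).$$
If $\log g\ge C_3V(V^2+\Lambda)$ with $C_3$ large, the right side is at most $\log g$. So by Theorem \ref{spiral}, $S$ $L$-spirals about some $K$. By Theorem \ref{short} and Proposition \ref{nomeridian}, $K$ is incompressible, and $N$ is Haken. The second statement follows from \cite{CaGo} and $\Lambda\le CV\log(1/\rho)$.\qed

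\begin{remark}
If $N$ has no geodesic shorter than $\mu$, then $m\le CV$ in \S4. The same proof then gives $G(N)\le e^{CV^2}$ for non Haken $N$.
\end{remark}

\noindent\emph{Proof of Corollary \ref{triang}.} Suppose that $M$ is hyperbolic. Straightening the tetrahedra gives $V\le Ct$. By Agol and Liu \cite[Theorem 9.1]{AL}, the diameter of $M$ is at most a constant times the presentation length of $\pi_1M$. So $R_i\le Ct$, and $\log(1/\ell_i)\le Ct$ because $a_i\ge c$. Thus $\Lambda\le CVt$, and Theorem \ref{main} gives $G(M)\le2^{CV^2t}$.

Otherwise, by geometrization, $M$ is Seifert fibered over $S^2$ with at most three exceptional fibers and nonzero Euler number. For $S^3$ and lens spaces $G(M)\le1$ \cite{Wa}, \cite{BO}. So let the multiplicities be $2\le p_1\le p_2\le p_3$. By \cite{MS} an irreducible splitting is vertical or horizontal. Vertical splittings have bounded genus. A horizontal one has genus $1-\chi(F)$, where $F$ is a connected horizontal surface in the exterior of one fiber. Now $F$ is a cyclic cover of a disc with at most three cone points, of degree at most $p_1p_2p_3$. So the genus is at most $2p_3^3+1$, and it suffices to show that $p_3\le C^t$.

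The real algebraic set $\mathrm{Hom}(\pi_1M,SO(3))$ is defined by equations of bounded degree in $O(t)$ variables. So it has at most $C^t$ components \cite{Mi}. If a representation does not kill the regular fiber, which is central, then its image lies in a copy of $O(2)$. The square of the fiber is torsion in the homology of $M$ and of each double cover, so its image has bounded order. Hence the rotation angle of the third exceptional fiber takes finitely many values, and is constant on each component.

On the other hand, $\pi_1M$ maps onto the $(p_1,p_2,p_3)$ triangle group. Choose rotations of orders dividing $p_1$ and $p_2$, with angles in $[2\pi/3,\pi]$. As the angle between their axes varies, the angle of their product takes every value in $[\pi/3,\pi]$. So each multiple of $2\pi/p_3$ in this interval occurs, and $p_3/3-1\le C^t$.\qed

\section{Examples}

The construction is that of Casson and Gordon; we only have to choose the slopes. Their theorem \cite[Appendix]{MS} is as follows. Suppose that a curve $\gamma$ on a weakly reducible Heegaard surface $S$ has complement incompressible in both handlebodies. Then $S$ becomes strongly irreducible after $1/q$ surgery on $\gamma$, relative to $S$, whenever $|q|\ge6$.
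\vskip8pt

\noindent\emph{Proof of Theorem \ref{examples}.} Let $X$ be the exterior of the two-bridge link with even continued fraction $[2,2,2,2,-2]$, and let $\partial_1X$ and $\partial_2X$ be its boundary tori. The link bounds a plumbing of five Hopf bands, so it is fibered. It has linking number $\pm1$ and is not a torus link, so it is hyperbolic. Like every two-bridge link exterior, $X$ contains no closed essential surface \cite{FH}.

Fix a large integer $A$, and let $x_j/y_j$ have continued fraction $[1;A,1,\dots,1]$, with $j$ final ones. Then $y_j$ grows exponentially in $j$. The class taking the values $x_j,y_j$ on the two oriented meridians lies in the fibered cone. Its fiber $F_j$ has $-\chi(F_j)$ comparable to $y_j$. It has one boundary curve on each torus, of slopes $\pm y_j/x_j$ and $\pm x_j/y_j$.

Fill $\partial_1X$ along $\partial F_j$. Fill $\partial_2X$ along a slope $\beta_0+q\,\partial F_j$, where $\beta_0$ is a Farey parent of $\partial F_j$ and $q\ge1$. The result $N_{j,q}$ is an open book whose page is $F_j$ with one boundary curve capped off. Two pages form a Heegaard surface of genus $-\chi(F_j)$. Changing $q$ is surgery on the binding, whose complement in this surface is incompressible in both handlebodies. So the splitting is strongly irreducible for all but at most eleven values of $q$.

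An incompressible surface in $N_{j,q}$ gives an essential surface in $X$ with nonempty boundary along the filling slopes. By Hatcher's theorem \cite{Hat}, the boundaries of essential surfaces lie in finitely many planes in $H_1(\partial X;\BR)$, none of which is $H_1(\partial_iX;\BR)$. So for all but finitely many slopes on $\partial_1X$, only a bounded number of slopes on $\partial_2X$ give Haken manifolds. For large $j$ we can therefore choose $q\le C$ so that $N_j=N_{j,q}$ is non Haken and the splitting is strongly irreducible. Then $G(N_j)\ge cy_j$.

Both filling slopes have length comparable to $y_j$. So for large $j$, $N_j$ is hyperbolic with volume less than that of $X$, and its core geodesics have length comparable to $y_j^{-2}$ \cite{NZ}. Both slopes have continued fractions with sum $O(j)$. Attaching layered solid tori to a fixed triangulation of $X$ gives a triangulation of $N_j$ with $O(j)$ tetrahedra.\qed

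\section{Towards an optimal bound}

Theorem \ref{examples} suggests the following statement, which we have not proved.

\begin{conjecture}
If a closed orientable non Haken 3-manifold $M$ has a triangulation with $t$ tetrahedra, then $G(M)\le2^{Ct}$.
\end{conjecture}

By Corollary \ref{triang} it holds for manifolds that are not hyperbolic, and for hyperbolic manifolds of bounded volume, with a constant depending on the bound. The main loss in our argument is that $S$ must stay near $K$ along a whole meridian, and Dirichlet's theorem raises the length of that meridian to the power $CV$. A version of Proposition \ref{nomeridian} for meridians of arbitrary length would remove most of this loss.

\end{document}
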